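# Optimal Edgeworth-type expansions over balls and quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a one-term Edgeworth expansion for a normalized sum of $n$ i.i.d. random vectors with finite fourth moments. It is uniform over all sets defined by a quadratic inequality, and hence over all Euclidean balls for every covariance matrix. The remainder is at most $C(\sqrt{L/n}+\kappa/n)$, where $C$ is absolute, $L$ is the largest fourth moment of a unit projection, and $\kappa\le Ld$ bounds the variance of normalized quadratic forms. This remainder is optimal for all values of the parameters. It yields the dimension-free Berry–Esseen bound $C\sqrt{\kappa/n}$. For sufficiently nondegenerate quadrics the remainder improves to $C\kappa/n$, which is also optimal. No smoothness of the distribution is assumed.

*Keywords:* Edgeworth series, dependence on dimension, Berry–Esseen inequality, quadratic forms, anti-concentration, chi-square approximation.

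## 1. Introduction

The Edgeworth series corrects the normal approximation by terms involving higher moments. We recall its first term. Let $X,X_1,\dots,X_n$ be i.i.d. in $\mathbb R^d$ with $\mathbb EX=0$, $\operatorname{Var}X=I_d$ and $\mathbb E\|X\|^4<\infty$. Put $S_n=n^{-1/2}\sum_iX_i$ and $T=\mathbb EX^{\otimes3}$, and let $Z\sim\mathcal N(0,I_d)$ have density $\varphi$. For fixed $d$, Cramér's condition gives, uniformly over convex sets [4],
$$\mathbb P(S_n\in B)=\mathbb P(Z\in B)-\frac1{6\sqrt n}\int_B\langle\varphi^{(3)}(x),T\rangle\,dx+o(n^{-1/2}).\tag{1.1}$$
A general positive definite covariance $\Sigma$ is reduced to this case by standardization, which turns balls into ellipsoids.

Expansion (1.1) does not track the dimension, and it fails for lattice distributions. Zhilova [14, Theorem 2.1] obtained a finite sample substitute. In terms of the standardized $X$, it bounds the error of the normal approximation over all balls by
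$$C\Big\{\|T\|_{\rm F}\,n^{-1/2}+\|\Sigma\|\|\Sigma^{-1}\|\sqrt{\mathbb E\|X\|^4/n}+\mathbb E\|X\|^4/n\Big\}.\tag{1.2}$$
Typically this is of order $d/\sqrt n$, against $d^{3/2}/\sqrt n$ in Bentkus [1]. Related fourth-moment bounds are due to Fang and Koike [7] and, for convex sets, to Zhilova [15].

The best general bound we know that is uniform over centers is that of Zhilova [16]. In the i.i.d. case it bounds the error over all ellipsoids by
$$94\sqrt{M_4/n},\qquad M_4=\sup\{\mathbb E(X^THX)^2:\ H\succeq0,\ \|H\|_{\rm F}=1\}\ge d.\tag{1.3}$$
That paper also gives a dimension-free bound for independent coordinates, and it separates the third-moment term when the sum has an independent Gaussian component.

For centered balls the rate $n^{-1}$ was proved by Bentkus and Götze [2] for $d\ge9$ and by Götze and Zaitsev [9] for $d\ge5$. Naumov, Samsonov, Spokoiny and Ulyanov [11] obtained $Cr/n$ with $r=\operatorname{tr}\Sigma/\|\Sigma\|$. Their constant depends on the directional fourth moments and on the ratio $\|\Sigma\|\operatorname{tr}\Sigma/\operatorname{tr}\Sigma^2$.

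### 1.1. Contribution and structure of the paper

Theorem 2.1 gives the optimal remainder in (1.1), uniformly over all quadrics, including indefinite ones. When the directional fourth moments are bounded, the remainder is $O(n^{-1/2}+d/n)$. For symmetric summands this replaces the rate $\sqrt{d/n}$ of (1.3). The theorem also replaces $M_4$ in (1.3) by a smaller quantity that need not grow with $d$. Theorem 2.2 removes the term of order $n^{-1/2}$ for nondegenerate quadrics.

Section 3 outlines the method. Section 4 treats symmetric distributions and optimality, and Section 5 treats score tests. Section 6 collects auxiliary statements. The proofs are in Sections 7 and 8.

### 1.2. Notation

We write $\|\cdot\|$ for Euclidean and operator norms and $\|\cdot\|_{\rm F}$ for the Frobenius norm. The letters $C,c$ denote positive absolute constants. For a class $\mathscr A$ of sets, $\Delta_{\mathscr A}=\sup_{B\in\mathscr A}|\mathbb P(S_n\in B)-\mathbb P(Z\in B)|$. The classes $\mathscr B_0\subset\mathscr B\subset\mathscr Q$ consist of the centered balls, all balls, and all sets $\{q\le0\}$ with $q$ a polynomial of degree at most two. The class $\mathscr Q$ is affine invariant.

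## 2. Higher-order approximation bounds

Define
$$L=\sup_{\|u\|=1}\mathbb E(u^TX)^4,\qquad \kappa=\max\Big\{L,\ \sup_{\|A\|_{\rm F}\le1}\operatorname{Var}(X^TAX)\Big\}.$$
Let $q(x)=x^TAx+b^Tx+q(0)$ be nonconstant, with $A$ symmetric. Let $|\lambda_1|\ge|\lambda_2|\ge\cdots$ be the eigenvalues of $A$, and fix orthonormal eigenvectors $e_j$. Put
$$\sigma^2=\|A\|_{\rm F}^2+\|b\|^2,\qquad \Lambda^2=\sum_{j\ge9}\lambda_j^2,\qquad
\kappa_A=\max\Big\{L,\ \Lambda^{-2}\sup_{|\beta_j|\le|\lambda_j|}\operatorname{Var}\sum_{j\ge9}\beta_j(e_j^TX)^2\Big\},$$
with $\kappa_A=L$ if $\Lambda=0$. Minkowski's inequality gives
$$1\le L\le\kappa_A\le\kappa\le Ld,\qquad \kappa_A\le L\Lambda^{-2}\Big(\sum_{j\ge9}|\lambda_j|\Big)^2\quad\text{if }\Lambda>0.\tag{2.1}$$
Denote the Edgeworth term and the remainder by
$$R_3(q)=-\frac16\int_{\{q\le0\}}\langle\varphi^{(3)}(x),T\rangle dx,\qquad
\mathcal R_n(q)=\Big|\mathbb P(q(S_n)\le0)-\mathbb P(q(Z)\le0)-\frac{R_3(q)}{\sqrt n}\Big|.$$

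**Theorem 2.1.** *For all $d$, $n$ and $q$,*
$$\mathcal R_n(q)\le C\Big(\sqrt{\frac Ln}+\frac{\kappa_A}n\Big),\qquad |R_3(q)|\le C\sqrt{\kappa_A}.$$

**Corollary 2.1.** *We have $\Delta_{\mathscr Q}\le C\sqrt{\kappa/n}$ and*
$$\Delta_{\mathscr B}\le C\Big(\frac{\|\mathbb E(\|X\|^2X)\|}{\sqrt{dn}}+\sqrt{\frac Ln}+\frac\kappa n\Big).$$

**Remark 2.1.** Splitting $A$ into its positive and negative parts shows that $\kappa\le M_4\le\mathbb E\|X\|^4$. Also $M_4\le\kappa+d$. So, up to the absolute constant, Corollary 2.1 implies (1.2) and (1.3).

The gain can be a factor of order $\sqrt d$. If $X$ satisfies a Poincaré inequality with constant $C_P$, then $\kappa\le1+4C_P$. If its coordinates are independent, then $\kappa\le\max\{3,\max_j\mathbb E(e_j^TX)^4\}$, where $e_j$ is now the standard basis. In both cases $M_4\ge d$.

The term $\sqrt{L/n}$ accounts for lattice effects. It disappears when the quadratic part is sufficiently nondegenerate.

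**Theorem 2.2.** *If $\Lambda>0$, then*
$$\mathcal R_n(q)\le \frac Cn\Big\{\kappa_A+L\Big(\frac\sigma\Lambda\Big)^4\Big\}.$$

**Corollary 2.2.** (i) *If $d\ge5$, then $\Delta_{\mathscr B_0}\le C\kappa/n$.*

(ii) *Let $\Sigma\succeq0$ be nonzero with $\operatorname{tr}\Sigma^2\ge9\|\Sigma\|^2$. For $q(x)=\|\Sigma^{1/2}x-a\|^2-y$, with any $a\in\mathbb R^d$ and $y\in\mathbb R$,*
$$\mathcal R_n(q)\le\frac Cn\Big[\min\Big\{\kappa,\ L\frac{(\operatorname{tr}\Sigma)^2}{\operatorname{tr}\Sigma^2}\Big\}+L\Big(\frac{a^T\Sigma a}{\operatorname{tr}\Sigma^2}\Big)^2\Big].$$
*If $a=0$, then $R_3(q)=0$.*

**Remark 2.2.** Part (ii) contains the rate $r/n$ of [11] for i.i.d. summands with $\operatorname{tr}\Sigma^2\ge9\|\Sigma\|^2$. It also allows shifted balls, is linear in $L$, and is $O(1/n)$ for centered balls in every dimension when $\kappa$ is bounded.

In other respects the earlier results are more general. Both [11] and [16] allow non-identically distributed summands, [11] requires only $\operatorname{tr}\Sigma^2\ge6\|\Sigma\|^2$, and [16] has explicit constants and covers moments of order below four. We do not claim that the index $9$ or the exponent $4$ in Theorem 2.2 is optimal.

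## 3. Proof technique

Following the idea of [14], we compare $S_n$ with a sum $V$ that has the same first three moments and a Gaussian component. The construction in [14] multiplies each summand by a random scalar, which makes $\kappa$ at least of order $d$. We use instead that
$$X_1+\dots+X_8\qquad\text{and}\qquad 2X+2Z$$
have the same moments up to order three.

The blocks are exchanged one at a time, and the accumulated Gaussian part smooths the indicator, as in [1]. An explicit Laplace transform shows that each exchange costs only $L$ and a *centered* quadratic moment. It also localizes the cost near the surface $\{q=0\}$.

The relevant neighborhoods of this surface have the form $\{|q|\le\epsilon\|\nabla q\|\}$, as in Kane [10]. We bound their probability through the recent solution [12] of the asymptotic Gotsman–Linial conjecture. No induction on $n$ is needed.

For Theorem 2.2 we adapt Götze's symmetrization inequality [8] and the discretization and multiplicative inequality of Bentkus and Götze [2, 3]. A determinant estimate makes them independent of the dimension.

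## 4. Symmetric distributions and optimality of the error rate

If $T=0$, Theorem 2.1 gives
$$\Delta_{\mathscr Q}\le C\big(\sqrt{L/n}+\kappa/n\big).\tag{4.1}$$
For bounded $L$ this is $O(n^{-1/2}+d/n)$. The rate in [14, Theorem 4.1], obtained under sixth-moment and moment matching conditions, is $(d^{3/2}/n)^{1/2}$. The lower bound of order $d^{3/2}/n$ stated in that section for Portnoy's example [13] is incompatible with (4.1). That this lower bound fails was already observed in [11].

The remainders in Theorem 2.1 and Corollary 2.2(i) cannot be improved, in the whole range of parameters allowed by (2.1).

**Proposition 4.1.** *Let $d,n\ge1$ and $1\le L_0\le\kappa_0\le L_0d$. There are symmetric distributions with $L\le CL_0$ and $\kappa\le C\kappa_0$ for which, respectively,*
$$\Delta_{\mathscr B}\ge c\min\{1,\sqrt{L_0/n}\}\qquad\text{and}\qquad\Delta_{\mathscr B_0}\ge c\min\{1,\kappa_0/n\}.$$

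The second example is a Gaussian scale mixture, as in [13, 7, 11]. Without symmetry the order $\sqrt{d/n}$ is attained over balls with bounded $L$; see [16, Theorems 3.3 and 3.4].

## 5. Score tests

Under a simple null hypothesis, Rao's statistic equals $\|S_n\|^2$, where $X$ is the standardized score of one observation. By Corollary 2.2(i), for $d\ge5$ the level of the chi-square test is in error by at most $C\kappa/n$. For the multinomial model this takes a simple form.

**Corollary 5.1.** *Let $\chi^2$ be Pearson's statistic for $n$ observations in $d+1\ge6$ cells with probabilities $p_j>0$. Then*
$$\sup_y|\mathbb P(\chi^2\le y)-\mathbb P(\|Z\|^2\le y)|\le\frac{C}{n\min_jp_j}.$$

## 6. Statements used in the proofs

We use Esseen's concentration inequality [6]: for a random vector $W$ in $\mathbb R^k$,
$$\sup_a\mathbb P(\|W-a\|\le r)\le C_k\,r^k\int_{\|t\|\le1/r}|\mathbb Ee^{it^TW}|\,dt.\tag{6.1}$$
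We also use his smoothing inequality [5]. For distribution functions $F,G$ with characteristic functions $\hat F,\hat G$ and any $N>0$,
$$\sup|F-G|\le C\int_0^N|\hat F(t)-\hat G(t)|\,\frac{dt}t+\frac{C\sup G'}N.\tag{6.2}$$
Götze and Zaitsev [9, Theorem 1.2] proved that $\Delta_{\mathscr B_0}\le c_d\,\mathbb E\|X\|^4/n$ for $d\ge5$, with $c_d$ depending only on $d$. We need this only for $5\le d\le8$.

If $a_1\ge a_2\ge\dots\ge0$, then the sum of the $a_j$ over any residue class modulo $k$ is at least $k^{-1}\sum_{j\ge k}a_j$. In particular,
$$\prod_j(1+t^2\lambda_j^2)\ge(1+t^2\Lambda^2/9)^9.\tag{6.3}$$

The next theorem is due to [12]. Since it is recent, we include a proof, for which no novelty is claimed.

**Theorem 6.1.** *Let $p$ be a polynomial of degree at most $k$ on $\{\pm1\}^N$, and let $f=\mathbf 1\{p\le0\}$. Let $\varepsilon$ be uniform, and let $\varepsilon^{(i)}$ be $\varepsilon$ with its $i$th sign flipped. Then $\sum_i\mathbb P(f(\varepsilon)\ne f(\varepsilon^{(i)}))\le8k\sqrt N$.*

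*Proof.* After subtracting a small constant, we may assume that $p$ has no zeros. Consider functions on the cube with the counting inner product. Let $\mathcal V_r=\{\sqrt{|p|}\,g:\deg g\le r\}$, and let $\Pi_r$ be the projection onto $\mathcal V_r\ominus\mathcal V_{r-1}$; its rank is $\binom Nr$. Put $B=\sum_r(r-N/2)\Pi_r$, so that $\|B\|_{\rm F}^2=N2^N/4$.

Multiplication $\Xi_i$ by $x_i$ is symmetric and maps $\mathcal V_r$ into $\mathcal V_{r+1}$. Hence $\Pi_r\Xi_i\Pi_s=0$ for $|r-s|>1$. It follows that $[B,\Xi_i]$ is the entrywise imaginary part of $e^{\mathrm i\pi B/2}\Xi_ie^{-\mathrm i\pi B/2}$, so its norm is at most one. Its entries are $B_{xy}(y_i-x_i)$. Therefore $|B_{xy}|\le1/2$ for $x\ne y$, and
$$\sum_{x,y}\operatorname{dist}(x,y)B_{xy}^2\le N2^N/4,$$
where $\operatorname{dist}$ is the Hamming distance. Let $D_0,D_1,D_2$ be the sums of $B_{xy}^2$ over distances $0$, $1$ and $\ge2$. Then $D_2\le D_0$, and
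$$\sum_{\operatorname{dist}(x,y)=1}(1/4-B_{xy}^2)=D_0+D_2\le2D_0.$$

Let $H$ be multiplication by $h=x_1\cdots x_N\operatorname{sgn}p$. If $f$ changes along an edge $(x,y)$, then $h(x)=h(y)$. The number of such ordered edges is thus at most
$$2\sum_{x,y}B_{xy}^2(h(x)+h(y))^2=2\|BH+HB\|_{\rm F}^2=2^{N+1}\,\mathbb E(U-U')^2.$$
Here $(U,U')=(r-N/2,\,N/2-s)$ with probability $2^{-N}\|\Pi_rH\Pi_s\|_{\rm F}^2$. Both marginals are centered binomial.

The monomial $x_1\cdots x_N$ is orthogonal to all polynomials of degree below $N$. So $\Pi_rH\Pi_s=0$ for $r+s+k<N$, that is, $U'-U\le k$. For $g(u)=u|u|$ we have $\mathbb Eg(U)=\mathbb Eg(U')$, and hence
$$\mathbb E(U-U')^2\le2\mathbb E|g(U)-g(U')|=4\mathbb E(g(U')-g(U))_+\le4k\,\mathbb E(|U|+|U'|)\le4k\sqrt N.\qquad\square$$

## 7. Proofs of Theorems 2.1 and 2.2

We work in the basis $(e_j)$. For a centered vector $\xi$ write $Q_B(\xi)=\xi^TB\xi-\mathbb E\xi^TB\xi$. Say that $\xi$ has *moment bounds* $(\ell,\ell')$ if

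- $\mathbb E(u^T\xi)^4\le\ell\|u\|^4$ for all $u$;
- $\mathbb EQ_B(\xi)^2\le\ell'\Lambda^2$ for all real diagonal $B$ with $|B_{jj}|\le|\lambda_j|\mathbf 1\{j\ge9\}$.

This notion, like $\kappa_A$, does not change when $A$ is multiplied by a nonzero scalar. Minkowski's inequality gives $\mathbb E\|B\xi\|^4\le\ell\|B\|_{\rm F}^4$ for real $B$, and the same up to a constant for complex $B$. Treating the first eight entries separately, we get for complex diagonal $B$ with $|B_{jj}|\le y|\lambda_j|$
$$\mathbb E|Q_B(\xi)|^2\le C(\ell\|B\|_{\rm F}^2+\ell'y^2\Lambda^2).\tag{7.1}$$
The vector $Z$ has bounds $(3,2)$. A sum of $\tau n$ independent copies of $X/\sqrt n$ has bounds $(3\tau^2+\tau L/n,\ 2\tau^2+\tau\kappa_A/n)$.

Call $W$ *regular* if $W=\alpha S_{n'}+W'$, where $n/20\le n'\le n$, $1/5\le\alpha\le2$, and $W'$ is independent of $S_{n'}$. By conditioning on $W'$ and rescaling $q$, it suffices to prove the next two lemmas for $W=S_n$.

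### 7.1. Anti-concentration

Put
$$\rho(x)^2=\sum_j\min\{1,\Lambda^2/\lambda_j^2\}\,(\partial_jq(x))^2\le\|\nabla q(x)\|^2,$$
where the minimum is $1$ if $\lambda_j=0$.

**Lemma 7.1.** *For regular $W$ and $r>0$,*
$$\mathbb P(\|\nabla q(W)\|<r\|A\|_{\rm F})\le C(r+\sqrt{L/n}),\qquad \mathbb P(\rho(W)<r\Lambda)\le C(r+\sqrt{L/n})^9.$$

*Proof.* We may assume $r\ge\sqrt{L/n}$. Both events are contained in events of the form $\{\|BS_n+b'\|<rB_k\}$. Here $B$ is diagonal with $|B_{jj}|$ nonincreasing, $B_k^2=\sum_{j\ge k}B_{jj}^2$, and $k=1$ or $9$. For the second event, $|B_{jj}|=2\min\{|\lambda_j|,\Lambda\}$ and $B_9=2\Lambda$.

Take independent random signs $\varepsilon_j$, and for $1\le l\le k$ put
$$y_l=\sum_{j\equiv l\ (\mathrm{mod}\ k)}\varepsilon_j(BS_n+b')_j.$$
Since $\mathbb E_\varepsilon\|y\|^2=\|BS_n+b'\|^2$, the probability in question is at most $2\max_\varepsilon\mathbb P(\|y\|\le\sqrt2\,rB_k)$.

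For fixed signs, the $y_l$ are affine functions of $S_n$ with orthogonal gradients of length at least $B_k/\sqrt k$. So the last event confines a $k$-dimensional orthogonal projection of $S_n$ to a ball of radius $Cr$. Taylor's formula and $\mathbb E|u^TX|^3\le\sqrt L\|u\|^3$ give $|\mathbb Ee^{it^TS_n}|\le e^{-\|t\|^2/3}$ for $\|t\|\le\sqrt{n/L}$. Now apply (6.1). $\square$

Put $\epsilon_n=\sqrt{L/n}+\kappa_A/n$ and
$$\omega_s(x)=\Big(1+\frac{q(x)^2}{s\|\nabla q(x)\|^2+s^2\|A\|_{\rm F}^2}\Big)^{-1}.$$

**Lemma 7.2.** *For regular $W$ and $s\ge\epsilon_n^2$, we have $\mathbb E\omega_s(W)\le C\sqrt s$.*

*Proof.* It suffices to show that, for $\epsilon\ge\epsilon_n$,
$$\mathbb P\big(|q(S_n)|\le\epsilon\|\nabla q(S_n)\|+\epsilon^2\|A\|_{\rm F}\big)\le C\epsilon.\tag{7.2}$$
Indeed, (7.2) with $\epsilon=2^j\sqrt s$ gives $\mathbb E\omega_s\le C\sum_{j\ge0}4^{-j}2^j\sqrt s$.

We may assume that $\epsilon$ is smaller than an absolute constant. Let $m=\lceil(32\epsilon)^2n\rceil$, $\tau=m/n$ and $N=\lfloor n/m\rfloor$. Let $\xi,\xi',\xi_1,\dots,\xi_N$ be independent, each a sum of $m$ copies of $X/\sqrt n$. By conditioning on the unused summands, it suffices to prove (7.2) with $S_n$ replaced by the regular vector $W=\sum_j\xi_j$.

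Let $f=\mathbf 1\{q-\tau\operatorname{tr}A\le0\}$. Pair each of the $N+1$ blocks $\xi,\xi_1,\dots,\xi_N$ with an independent copy, and let a random sign select one member of each pair. Given the pairs, $q$ evaluated at the selected sum is a polynomial of degree at most two in the signs. Theorem 6.1 and symmetry between the blocks give
$$\mathbb P\big(f(W+\xi)\ne f(W+\xi')\big)\le16(N+1)^{-1/2}\le C\epsilon.\tag{7.3}$$

For fixed $w$,
$$q(w+\xi)-\tau\operatorname{tr}A=q(w)+\nabla q(w)^T\xi+Q_A(\xi).$$
Since $\tau\ge L/n$, the linear term has kurtosis at most $4$. By the Paley–Zygmund inequality, it exceeds $\sqrt\tau\|\nabla q(w)\|/8$ with probability at least $1/64$, and so does its negative. By (7.1),
$$\mathbb EQ_A(\xi)^2\le C\tau(\tau\|A\|_{\rm F}^2+\Lambda^2\kappa_A/n).$$

Suppose that $w$ satisfies the inequality in (7.2), and that for a large absolute constant $K$
$$\|\nabla q(w)\|\ge K\max\{\sqrt\tau\|A\|_{\rm F},\ \Lambda\sqrt{\kappa_A/n}\}.\tag{7.4}$$
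Then $|q(w)|\le\sqrt\tau\|\nabla q(w)\|/16$, and $|Q_A(\xi)|$ exceeds this level with probability at most $1/128$. So $f(w+\xi)$ takes each of its two values with probability at least $1/128$. By (7.3), such $w$ have probability at most $C\epsilon$ under the law of $W$. By Lemma 7.1, (7.4) fails with probability at most $C\epsilon+C(\kappa_A/n)^{9/2}\le C\epsilon$. $\square$

### 7.2. One replacement step

**Lemma 7.3.** *Let $u(x)=\mathbb P(q(x+Z)\le0)$, $u_T=\langle u^{(3)},T\rangle$ and $0\le\tau\le1$. Put*
$$\mu=q(0)+(1+\tau)\operatorname{tr}A,\qquad\theta=\min\{1,\Lambda^2/\rho(0)^2\},$$
*with $\theta=0$ if $\Lambda=0$.*

(a) *We have $\sup|u_T|\le C\sqrt{\kappa_A}$.*

(b) *Let $\xi,\xi'$ be centered, with covariance $\tau I_d$, equal third moments, and moment bounds $(\ell,\ell')$. Then*
$$|\mathbb Eu(\xi)-\mathbb Eu(\xi')|\le C\,\frac{\ell+\ell'\theta}{1+\mu^2/\sigma^2}.$$

(c) *For $\xi=\sqrt\tau X$ and $\zeta=\sqrt\tau Z$,*
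$$\Big|\mathbb Eu(\xi)-\mathbb Eu(\zeta)-\tfrac16\tau^{3/2}\,\mathbb Eu_T(\zeta)\Big|\le C\kappa_A\tau^2,$$
$$|\mathbb Eu_T(\xi)-\mathbb Eu_T(\zeta)|\le C\kappa_A\tau^{3/2}(1+\sqrt{\kappa_A\tau}).$$

*Proof.* Normalize so that $\sigma=1$. Replacing $q$ by $-q$ turns $u$ into $1-u$, so we may assume $\mu\le0$. We prove the claims for $f_0=1-u$ and $f_1=-u_T$.

*Step 1: the Laplace transform.* For $z=1/4+it$, a Gaussian integral gives
$$G(z,x):=\mathbb Ee^{zq(x+Z)}=G(z,0)\,e^{x^TMx+v^Tx},$$
where $M=zA(I-2zA)^{-1}$ and $v=z(I-2zA)^{-1}b$. With $r_j=1-\lambda_j/2\in[1/2,3/2]$, it also gives
$$\frac{|G(z,0)|}{G(1/4,0)}=\prod_j\Big(1+\frac{4t^2\lambda_j^2}{r_j^2}\Big)^{-1/4}\exp\Big\{-\frac{t^2b_j^2}{2r_j(r_j^2+4t^2\lambda_j^2)}\Big\},$$
and $G(1/4,0)\le Ce^{(q(0)+\operatorname{tr}A)/4}$.

Put $D=1+|z|\Lambda$. The product has three upper bounds:

- $C|z|^{-1/2}$, because its power $-4$ is at least $1+ct^2\sigma^2$;
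- $C\exp(-c\|M\|_{\rm F}^2-c\|v\|^2)$, because $\log(1+y)\ge y/(1+y)$;
- $CD^{-9/2}$, by (6.3).

Take their geometric mean with weights $1/6,1/6,2/3$.

Translating $q$ by $x$ replaces $b$ by $b+2Ax$ and $v$ by $v+2Mx$. If $\|Ax\|\le1/4$, the new value of $\sigma$ lies in $[1/2,3/2]$, and the same estimates apply. For such $x$ we obtain
$$|G(z,x)|\le Ce^{(q(x)+\operatorname{tr}A)/4}|z|^{-1/12}D^{-3}\exp(-c\|M\|_{\rm F}^2-c\|v+2Mx\|^2).\tag{7.5}$$

Laplace inversion and differentiation under the integral give, for $\|Ax\|<1/4$ and $\nu=0,1$,
$$f_\nu(x)=\frac1{2\pi i}\int_{\operatorname{Re}z=1/4}G(z,x)\,p_\nu(v+2Mx)\,\frac{dz}z,\tag{7.6}$$
where $p_0=1$ and
$$p_1(y)=\mathbb E\big[(y^TX)^3+6\,(y^TX)\,Q_M(X)\big].$$
Since $|M_{jj}|\le2|z||\lambda_j|$, (7.1) yields for complex $y$
$$|p_\nu(y)|\le C\kappa_A^{\nu/2}D\,(1+\|M\|_{\rm F}+\|y\|)^3.\tag{7.7}$$
Taking $\tau=0$ and $x=0$ in (7.5)–(7.7) proves $|u_T(0)|\le C\sqrt{\kappa_A}$. Part (a) follows by translation.

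*Step 2: the expansion.* Let $\xi$ be as in (b). Put
$$h=1+\|M\|_{\rm F}+\|v\|,\qquad \Psi=e^{\mu/4}|z|^{-1/12}D^{-3},\qquad \mathcal G=G(z,0)e^{\tau\operatorname{tr}M}.$$
We have $\operatorname{Re}M_{jj}\le\lambda_j/(4r_j)\le\lambda_j/4+\lambda_j^2$. Hence $|\mathcal G|\le C\Psi e^{-ch^2}$.

With $a=v^T\xi$, $g=2M\xi$ and $\beta=Q_M(\xi)$,
$$G(z,\xi)\,p_\nu(v+2M\xi)=\mathcal G\,e^{a+\beta}p_\nu(v+g).$$
Set
$$Y_0=4\|A\xi\|+|b^T\xi|+|Q_A(\xi)|^{1/2},\qquad Y=Y_0+|a|+\|g\|+|\beta|^{1/2},\qquad \Omega=\{Y_0<1\}.$$

We first bound the fourth moments of $Y_0$ and $Y$. Since $\Lambda\le1$ and $\rho(0)\le1$, we have $\Lambda^2\le\theta$. Moreover,
$$(1+2|z||\lambda_j|)\min\{1,\Lambda/|\lambda_j|\}\le2D,$$
so $\|v\|\ge|z|\rho(0)/(2D)$. Together with $|z|\Lambda\le D$, this gives $|z|\Lambda\le2Dh\sqrt\theta$. By (7.1),
$$\mathbb EY_0^4\le C(\ell+\ell'\theta),\qquad \mathbb EY^4\le Ch^4D^2(\ell+\ell'\theta).\tag{7.8}$$

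Let $J_r$ be the coefficient of $s^r$ in $e^{sa+s^2\beta}p_\nu(v+sg)$, and put $J=J_0+\dots+J_3$. By (7.7) and Cauchy's estimates on the disc $|s|\le2/Y$,
$$|J_r|\le C\kappa_A^{\nu/2}Dh^3(Y/2)^r.$$
We claim that
$$\big|\mathbf 1_\Omega\,G(z,\xi)\,p_\nu(v+g)-\mathcal GJ\big|\le C\kappa_A^{\nu/2}\,\Psi Dh^{-4}Y^4.\tag{7.9}$$
If $Y<1$, then $\Omega$ holds, and we sum the terms with $r\ge4$.

If $Y\ge1$, then $\mathcal GJ$ itself obeys this bound. On $\Omega$ we have $q(\xi)+\operatorname{tr}A=\mu+b^T\xi+Q_A(\xi)\le\mu+2$. So (7.5) and (7.7) bound the other term by
$$C\kappa_A^{\nu/2}\Psi D\,(1+\|M\|_{\rm F}+\|v+g\|)^{-4}\le C\kappa_A^{\nu/2}\Psi Dh^{-4}(1+\|g\|)^4.$$
This proves (7.9).

Outside $\Omega$ we use different bounds. There $|f_1|\le C\sqrt{\kappa_A}\,Y_0^4$ by (a), and $f_0\le Y_0^4$. If $\mu<0$, Chebyshev's inequality also gives, outside $\Omega$,
$$f_0(\xi)\le\mu^{-2}\,\mathbb E_Z\big(q(\xi+Z)-\mu\big)^2\le C\mu^{-2}Y_0^4.$$

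Now take expectations in (7.9), integrate against $dz/z$, and use (7.6) and (7.8). The result is
$$\Big|\mathbb Ef_\nu(\xi)-\frac1{2\pi i}\int\mathcal G\,\mathbb EJ\,\frac{dz}z\Big|\le C(\ell+\ell'\theta)\times\begin{cases}(1+\mu^2)^{-1},&\nu=0,\\ \sqrt{\kappa_A},&\nu=1.\end{cases}\tag{7.10}$$

*Step 3: conclusion.* Each $J_r$ is a polynomial in $\xi$ of degree at most $r$. So $\mathbb EJ$ depends only on the first three moments of $\xi$, which proves (b).

In (c), both vectors have bounds $(3L\tau^2,2\kappa_A\tau^2)$. Their values of $\mathbb EJ_r$ agree for $r\le2$, and $\mathbb EJ_3(\zeta)=0$ because $J_3$ is odd. For $\nu=0$ we have $J_3=a^3/6+a\beta$, so $\mathbb EJ_3(\xi)=\tau^{3/2}p_1(v)/6$. Thus
$$\mathbb Ef_0(\xi)-\mathbb Ef_0(\zeta)=\tfrac16\tau^{3/2}\mathcal I+O(\kappa_A\tau^2),\qquad \mathcal I=\frac1{2\pi i}\int\mathcal G\,p_1(v)\frac{dz}z.$$
Next apply (7.10) with $\nu=1$ to $\zeta$, which has bounds $(3\tau^2,2\tau^2)$. Here $J_0=p_1(v)$, the odd terms have mean zero, and $\mathbb E|J_2|\le C\sqrt{\kappa_A}D^2h^5\tau$. Hence $\mathbb Ef_1(\zeta)=\mathcal I+O(\sqrt{\kappa_A}\,\tau)$. This proves the first bound in (c).

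For the second bound, let $I_r$ be the coefficient of $s^r$ in $e^{sa}p_1(v+sg)$. Then $J_3=I_3+\beta I_1$, and Cauchy's estimates give
$$|J_3|\le C\sqrt{\kappa_A}Dh^3(|a|+\|g\|)Y^2.$$
By the Cauchy–Schwarz inequality and (7.8), $\mathbb E|J_3(\xi)|\le C\kappa_AD^2h^6\tau^{3/2}$. Now use (7.10) with $\nu=1$. $\square$

Since $R_3(q)=u_T(0)/6$, part (a) proves the second assertion of Theorem 2.1. In particular,
$$\mathcal R_n(q)\le C(1+\kappa_A/n).\tag{7.11}$$
So in both theorems we may assume that $n\ge100$ and $\kappa_A\le n$.

### 7.3. The approximating sum

Let $m=\lfloor n/8\rfloor$. Write $S_n=\xi_1+\dots+\xi_m+\xi_0$, where $\xi_1,\dots,\xi_m$ are blocks of eight summands and $\xi_0$ contains the rest. With new independent copies of $X$ and $Z$, put
$$\xi_j'=2(X_j'+Z_j)/\sqrt n,\qquad V=\xi_1'+\dots+\xi_m'+\xi_0,\qquad H_j=\sum_{1\le i<j}\xi_i'+\sum_{i>j}\xi_i+\xi_0.$$
For $j\ge1$, the vectors $\xi_j$ and $\xi_j'$ have covariance $(8/n)I_d$, equal third moments, and bounds $(CL/n^2,C\kappa_A/n^2)$.

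Each $H_j$ contains at least $n/20$ copies of $X/\sqrt n$ or at least $n/20$ copies of $2X/\sqrt n$. Hence its non-Gaussian part $W_j$ is regular. The vector $V$ is regular as well.

**Lemma 7.4.** $\ |\mathbb P(q(V)\le0)-\mathbb P(q(Z)\le0)-n^{-1/2}R_3(q)|\le C\kappa_A/n$.

*Proof.* In distribution, $V=\sqrt s\,Z+\sum_j\sqrt{\tau_j}X_j$, where
$$s=4m/n\in[1/4,1/2],\qquad\tau_j\in\{1/n,4/n\},\qquad\sum\tau_j=1-s,\qquad\sum\tau_j^{3/2}=n^{-1/2}.$$
Put $U(x)=\mathbb P(q(x+\sqrt sZ)\le0)$ and $U_T=\langle U^{(3)},T\rangle$.

Replace the $X_j$ by Gaussian vectors one at a time. At each step condition on the sum $w$ of the other terms, and apply Lemma 7.3(c) to $q(w+\sqrt s\,\cdot)$. The first bound there gives
$$\mathbb P(q(V)\le0)-\mathbb P(q(Z)\le0)=\tfrac16\sum_j\tau_j^{3/2}\,\mathbb EU_T(V_j)+O(\kappa_A/n),$$
where $V_j$ is $\sum_i\sqrt{\tau_i}X_i$ with its first $j$ terms replaced. Use the second bound to replace the remaining terms of $V_j$. It gives
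$$\mathbb EU_T(V_j)=\mathbb EU_T(\sqrt{1-s}\,Z)+O(\kappa_An^{-1/2})=6R_3(q)+O(\kappa_An^{-1/2}).\qquad\square$$

**Proof of Theorem 2.1.** Let $\epsilon=3\epsilon_n$. By (7.11) we may assume $\epsilon\le1/2$. By Lemma 7.4 it remains to compare $S_n$ with $V$.

Put $q_\epsilon=q-\epsilon^2\operatorname{tr}A$. The variable $q_\epsilon(w+\epsilon Z)-q(w)$ is centered, with variance $\epsilon^2\|\nabla q(w)\|^2+2\epsilon^4\|A\|_{\rm F}^2$. Chebyshev's inequality and Lemma 7.2 give, for $W=S_n$ and for $W=V$,
$$|\mathbb P(q(W)\le0)-\mathbb P(q_\epsilon(W+\epsilon Z)\le0)|\le3\,\mathbb E\omega_{\epsilon^2}(W)\le C\epsilon.$$

Now exchange $\xi_j$ for $\xi_j'$, for $j=1,\dots,m$, in the smoothed probability. At step $j$ the Gaussian part of $H_j+\epsilon Z$ has covariance $s_jI_d$, where
$$s_j=\epsilon^2+4(j-1)/n\in[9/n,1].$$
Condition on $W_j$, and apply Lemma 7.3(b) to the polynomial $q_\epsilon(W_j+\sqrt{s_j}\,\cdot)$ and the vectors $\xi_j/\sqrt{s_j}$, $\xi_j'/\sqrt{s_j}$. The error at this step is at most
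$$\frac C{(ns_j)^2}\,\mathbb E\big[(L+\kappa_A\theta_j)\,\omega_{s_j}(W_j)\big],\qquad\theta_j=\min\Big\{1,\frac{s_j\Lambda^2}{\rho(W_j)^2}\Big\}.$$
Here $\omega_{s_j}$ is formed from $q$ plus a deterministic constant, and $\theta_j=0$ if $\Lambda=0$.

Lemma 7.2 gives $\mathbb E\omega_{s_j}(W_j)\le Cs_j^{1/2}$. Together with Lemma 7.1 and $\sqrt{L/n}\le s_j^{1/8}$, it also gives
$$\mathbb E[\theta_j\omega_{s_j}(W_j)]\le s_j^{3/4}\,\mathbb E\omega_{s_j}(W_j)+\mathbb P(\rho(W_j)<s_j^{1/8}\Lambda)\le Cs_j^{9/8}.$$
The total error of the exchanges is therefore at most
$$\frac C{n^2}\sum_{j\le m}\big(Ls_j^{-3/2}+\kappa_As_j^{-7/8}\big)\le C\Big(\frac L{n\epsilon}+\frac{\kappa_A}n\Big)\le C\epsilon_n.\qquad\square$$

### 7.4. The remainder of order $1/n$

From now on $\sigma=1$, $\Lambda>0$ and $N=n/L$. Put $\mathcal M(0)=1$ and
$$\mathcal M(t)=\min\Big\{1,\ \frac1\Lambda\Big(\frac1{|t|}+\frac{|t|}N\Big)\Big\}^{9/2}.$$

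**Lemma 7.5.** *There is a random function $\psi:\mathbb R\to[0,1]$ with $\psi(0)=1$ and the following two properties. For all $t\in\mathbb R$ and $y\in\mathbb R^d$,*
$$|\mathbb E\exp(itS_n^TAS_n+iy^TS_n)|\le\mathbb E\psi(t).$$
*With probability at least $1-Ce^{-cN}$,*
$$\psi(t)\psi(t')\le C\mathcal M(t-t')\quad\text{for all }t,t'.$$

*Proof.* We may assume that $N$ is large.

*Step 1: reduction to signs.* Let $l=\lceil L\rceil$ and $R=\lfloor n/(18l)\rfloor$. Take $18R$ disjoint sums of $l$ of the $X_i$, and pair each with an independent copy. Let $y_i$ be the difference within the $i$th pair, divided by $\sqrt{2l}$. The $y_i$ are i.i.d. and isotropic, with $\mathbb E(u^Ty_i)^4\le4\|u\|^4$. In distribution,
$$S_n=S^\circ+\gamma\sum_i\varepsilon_iy_i,\qquad\gamma^2=l/(2n),$$
where the signs $\varepsilon_i$ are independent of $S^\circ$ and of the $y_i$. Both $R$ and $\gamma^{-2}$ are of order $N$.

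Put $a_{ij}=\gamma^2y_i^TAy_j$ and $Q(\varepsilon)=\sum a_{ij}\varepsilon_i\varepsilon_j$, and define
$$\psi(t)=\sup_{w\in\mathbb R^{18R}}|\mathbb E_\varepsilon e^{itQ(\varepsilon)+iw^T\varepsilon}|.$$
The first property is immediate.

*Step 2: symmetrization.* Fix the $y_i$, and put $s=t-t'\neq0$. For independent sign vectors $\varepsilon,\varepsilon'$ write $\varepsilon=u+v$ and $\varepsilon'=u-v$. Given $v$, the vector $u$ consists of independent signs on $\{i:v_i=0\}$ and vanishes elsewhere. Also, $tQ(\varepsilon)-t'Q(\varepsilon')$ equals $sQ(u)$ plus an affine function of $u$.

Split the indices into two halves $I,J$. Let $u_J'$ be an independent copy of $u_J$ given $v$. The Cauchy–Schwarz inequality in $(v,u_I)$ gives
$$(\psi(t)\psi(t'))^2\le\mathbb E\prod_{i\in I:\,v_i=0}\Big|\cos\Big(4s\sum_{j\in J}a_{ij}\eta_j'\Big)\Big|,\qquad\eta_j'=(u_j-u_j')/2.$$
Average over $v_I$, and use $(1+|\cos x|)/2\le(7+\cos2x)/8$. We get
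$$(\psi(t)\psi(t'))^2\le\Theta:=\mathbb E\exp\Big(8is\sum_{i\in I,\,j\in J}a_{ij}\eta_i\eta_j'\Big).$$
Here all $\eta_i,\eta_j'$ are independent. Their characteristic functions are $(7+\cos x)/8$ and $(3+\cos x)/4$ respectively, and both take values in $[0,1]$.

*Step 3: nondegenerate blocks.* Split $I$ into groups $I_1,\dots,I_R$ and $J$ into groups $J_1,\dots,J_R$, all of size nine. Let $B=B_{\alpha\beta}=(y_i^TAy_j)_{i\in I_\alpha,\,j\in J_\beta}$, and let $E_k$ be the $k$th elementary symmetric function of the $\lambda_j^2$.

The Cauchy–Binet formula and isotropy give $\mathbb E(\det B)^2=(9!)^2E_9$. In the same way, each minor of order eight has second moment $(8!)^2E_8$. Moreover, $9E_9\ge\Lambda^2E_8$.

The determinant is multilinear in 18 independent vectors. Apply the bound $\mathbb E\|Fy_i\|^4\le4\|F\|_{\rm F}^4$, valid for every matrix $F$, to each vector in turn. This gives $\mathbb E(\det B)^4\le4^{18}(\mathbb E(\det B)^2)^2$.

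Apply the Paley–Zygmund inequality to $(\det B)^2$, and Markov's inequality to $B$ and its adjugate. With probability at least an absolute constant $p_*>0$, we obtain
$$\|B\|\le C,\qquad\|B^{-1}\|\le C/\Lambda.$$
Call the pair $(\alpha,\beta)$ *good* in that case.

With probability at least $p_*/2$, the vectors of the group $I_\alpha$ are such that the conditional probability of a good pair is at least $p_*/2$. Put $R'=\lceil p_*R/4\rceil$, and apply Hoeffding's inequality first in $\alpha$ and then in $\beta$. With probability at least $1-Ce^{-cN}$, there are $R'$ indices $\alpha$ that each have $R'$ good partners $\beta$. Assume that this event holds.

*Step 4: counting.* In $\Theta$, integrate out $\eta$. This gives a product over $\alpha$ of factors in $[0,1]$. Keep the $R'$ selected factors and apply Hölder's inequality. Then $\Theta$ is at most the expected $R'$th power of one of these factors.

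This power is the characteristic function of a vector $U\in\mathbb Z^9$, the sum of $R'$ independent copies of $(\eta_i)_{i\in I_\alpha}$. Now integrate out $\eta'$, keep the $R'$ good partners, and apply Hölder's inequality again. For some good pair, with $H=8s\gamma^2B_{\alpha\beta}^T$,
$$\Theta\le\mathbb E\prod_{k=1}^9\Big(\frac{3+\cos(HU)_k}4\Big)^{R'}\le\mathbb E\exp\{-cN\operatorname{dist}(HU,2\pi\mathbb Z^9)^2\}.$$
The coordinates of $U$ are independent lazy random walks, so $\mathbb P(U=k)\le CN^{-9/2}e^{-c\|k\|^2/N}$. Hence
$$\Theta\le CN^{-9/2}\sum_{k,k'\in\mathbb Z^9}\exp\{-c\|k\|^2/N-cN\|Hk-2\pi k'\|^2\}.$$

The singular values of $H$ lie in $[c|s|\Lambda/N,\ C|s|/N]$. The negative of the exponent is therefore at least
$$\frac{c\|k'\|^2}{1+s^2/N}+\frac{cs^2\Lambda^2}N\,\|k-2\pi H^{-1}k'\|^2.$$
Summing first over $k$ and then over $k'$, we obtain
$$\Theta\le C\Big[\frac1{\sqrt N}\Big(1+\frac{\sqrt N}{|s|\Lambda}\Big)\Big(1+\frac{|s|}{\sqrt N}\Big)\Big]^9\le C\Big[\frac1\Lambda\Big(\frac1{|s|}+\frac{|s|}N\Big)\Big]^9.\qquad\square$$

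**Proof of Theorem 2.2.** By (7.11) we may assume that $N\Lambda^4$ is large. By Lemma 7.4 it remains to compare $q(S_n)$ with $q(V)$. Let $\phi_S$ and $\phi_V$ be their characteristic functions.

The Gaussian component of $V$ and (6.3) give $|\phi_V(t)|\le C(1+|t|\Lambda)^{-9/2}$. So $q(V)$ has a density bounded by $C/\Lambda$. By (6.2) it suffices to prove
$$\int_0^N|\phi_S(t)-\phi_V(t)|\,\frac{dt}t\le C\Big(\frac{\kappa_A}n+\frac1{N\Lambda^4}\Big).\tag{7.12}$$

*The range $0<t\le\sqrt N$.* Fix $j$, and let $\xi$ be $\xi_j$ or $\xi_j'$. Then
$$tq(H_j+\xi)=tq(H_j)+\tfrac{8t}n\operatorname{tr}A+a+\beta,\qquad a=t\nabla q(H_j)^T\xi,\quad\beta=tQ_A(\xi).$$

Write $H_j=F_0+F_1+\dots+F_5$ with independent terms. Here $F_1,\dots,F_5$ each consist of $\lfloor n/100\rfloor$ summands, all of the type $X/\sqrt n$ or all of the type $2X/\sqrt n$. Lemma 7.5, with $t'=0$ and after rescaling, gives in the present range
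$$\sup_y|\mathbb E\exp(itF_k^TAF_k+iy^TF_k)|\le C(1+t\Lambda)^{-9/2},\qquad1\le k\le5.$$

For $r\le4$, expand $a^r=t^r(b^T\xi+2\sum_k\xi^TAF_k)^r$. Every resulting product omits one of $F_1,\dots,F_5$, and we integrate over that vector first. Also $\mathbb E(u^TF_k)^4\le C\|u\|^4$ for $0\le k\le5$, because $L\le n$. Thus, for $0\le\vartheta\le1$ and $0\le r\le4$,
$$\big|\mathbb E\big[e^{itq(H_j)+i\vartheta a}a^r\mid\xi\big]\big|\le C(1+t\Lambda)^{-9/2}\,t^r(|b^T\xi|+\|A\xi\|)^r.\tag{7.13}$$

Now use the identity
$$e^{i(a+\beta)}=\sum_{r\le3}\frac{(ia)^r}{r!}+i\beta(1+ia)+e^{ia}(e^{i\beta}-1-i\beta)+i\beta(e^{ia}-1-ia)+\Big(e^{ia}-\sum_{r\le3}\frac{(ia)^r}{r!}\Big).$$
The first two terms contribute equally for $\xi_j$ and $\xi_j'$, since the first three moments agree. In the last two terms, write the Taylor remainders in $a$ in integral form. Then (7.13) applies to the last three terms with $r=0,2,4$ respectively. Using (7.1) and summing over $j$, we get
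$$|\phi_S(t)-\phi_V(t)|\le\frac Cn\,\frac{(L+\kappa_A\Lambda^2)t^2+Lt^4}{(1+t\Lambda)^{9/2}}.$$
The integral of this bound against $dt/t$ is at most $C(\kappa_A+L\Lambda^{-4})/n$.

*The range $\sqrt N\le t\le N$.* The contribution of $\phi_V$ is at most $C/(N\Lambda^2)$. For $\phi_S$ we use $|\phi_S|\le\mathbb E\psi$. The exceptional event in Lemma 7.5 contributes at most $Ce^{-cN}\log N$.

Outside that event, fix $y\in(0,1]$ and put
$$\mathcal T=\{t\in[\sqrt N,N]:\psi(t)\ge y\},\qquad r=c\Lambda y^{4/9},$$
with $c$ small. By Lemma 7.5, the distance $s$ between any two distinct points of $\mathcal T\cup\{0\}$ satisfies $1/s+s/N\ge2r$.

It follows that $\mathcal T\subset[rN,N]$, and that each interval $[krN,(k+1)rN)$ meets $\mathcal T$ in a set of diameter at most $1/r$. Therefore
$$\int_{\mathcal T}\frac{dt}t\le\sum_{1\le k\le1/r}\frac1{kr^2N}\le\frac{C}{Nr^{17/8}}\le\frac{C\,y^{-17/18}}{N\Lambda^4}.$$
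Integration over $y\in(0,1]$ gives $\int_{\sqrt N}^N\psi(t)\,dt/t\le C/(N\Lambda^4)$. This completes the proof of (7.12). $\square$

## 8. Proofs of the corollaries and of Proposition 4.1

**Proof of Corollary 2.1.** The first bound is trivial if $\kappa>n$, and otherwise it follows from Theorem 2.1. For a ball, the matrix $M$ in (7.6) is scalar. Hence
$$|\mathbb E(v^TX)Q_M(X)|\le\|v\|\,\|M\|_{\rm F}\,\|\mathbb E(\|X\|^2X)\|/\sqrt d.$$
The proof of Lemma 7.3(a) then gives $|R_3(q)|\le C(\sqrt L+\|\mathbb E(\|X\|^2X)\|/\sqrt d)$. $\square$

**Proof of Corollary 2.2.** In (ii) we have
$$A=\Sigma,\qquad\sigma^2=\operatorname{tr}\Sigma^2+4a^T\Sigma a,\qquad\Lambda^2\ge\operatorname{tr}\Sigma^2-8\|\Sigma\|^2\ge\operatorname{tr}\Sigma^2/9.$$
Apply Theorem 2.2 and (2.1). If $a=0$, then $R_3(q)=0$ because $\varphi^{(3)}$ is odd. Taking $\Sigma=I_d$ proves (i) for $d\ge9$. For $5\le d\le8$, use the Götze–Zaitsev bound together with $\mathbb E\|X\|^4\le Ld^2$. $\square$

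**Proof of Proposition 4.1.** For the first example, take independent coordinates. Let the first one equal $\pm\sqrt{L_0}$ with probability $1/(2L_0)$ each, and $0$ otherwise. Let the others be standard normal. Then $\kappa\le\max\{3,L_0\}$.

With $\delta=\sqrt{L_0/n}$, the first coordinate of $S_n$ lies in $\delta\mathbb Z$. So the half-spaces $\{x_1<\delta/3\}$ and $\{x_1<2\delta/3\}$ have equal probabilities under $S_n$. Their Gaussian probabilities differ by at least $c\min\{1,\delta\}$. Both half-spaces are limits of balls, which proves the first bound.

For the second example, put $v=\kappa_0/d$ and $X=\sqrt\Gamma\,Z$, where $\Gamma$ is independent of $Z$ and has mean $1$ and variance $v$. If $v\le1$, let $\Gamma$ take the values $1\pm\sqrt v$. If $v>1$, let it take the values $0$ and $1+v$. Then $L=3(1+v)$ and $\kappa\le3(1+v)+vd$. In distribution $\|S_n\|^2=\bar\Gamma\|Z\|^2$, where $\bar\Gamma$ is the mean of $n$ copies of $\Gamma$.

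If $v\le n$, then $\mathbb E(\bar\Gamma-1)^4\le4v^2/n^2$, and the Paley–Zygmund inequality applies. If $v>n$, then $\mathbb P(\bar\Gamma=0)\ge1/e$. In both cases
$$\mathbb P\big((\bar\Gamma-1)^2\ge\tfrac12\min\{1,v/n\}\big)\ge c.$$

The function $F(y)=(y/d)^{d/2}e^{-(y-d)/2}$ has total variation $2$ on $[0,\infty)$. A gamma integral gives
$$\mathbb EF(r\|Z\|^2)=K_d\Big(1-\frac{(r-1)^2}{(r+1)^2}\Big)^{d/2},$$
where $K_d=\mathbb EF(\|Z\|^2)\ge c$ by Stirling's formula. Therefore
$$2\Delta_{\mathscr B_0}\ge\mathbb EF(\|Z\|^2)-\mathbb EF(\bar\Gamma\|Z\|^2)\ge c\,\mathbb E\min\{1,d(\bar\Gamma-1)^2\}\ge c\min\{1,\kappa_0/n\}.\qquad\square$$

**Proof of Corollary 5.1.** Let $J$ be the cell of one observation, and let $e_j$ be the standard basis of $\mathbb R^{d+1}$. Put $X=p_J^{-1/2}e_J-(\sqrt{p_j})_j$. This vector is centered and isotropic in the hyperplane orthogonal to $(\sqrt{p_j})_j$, and $\chi^2=\|S_n\|^2$. For a symmetric matrix $A$ acting on that hyperplane,
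$$\mathbb E(X^TAX)^2=\sum_jA_{jj}^2/p_j\le\|A\|_{\rm F}^2/\min_jp_j.$$
So $\kappa\le1/\min_jp_j$, and Corollary 2.2(i) applies. $\square$
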